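\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[english]{babel}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notations}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rad}{rad}

\newcommand\ot{\otimes}
\newcommand\one{\mathbf{1}}
\newcommand\Cc{\mathcal{C}}
\newcommand\Sc{\mathcal{S}}
\newcommand\Zc{\mathcal{Z}}
\newcommand\Zb{\mathbb{Z}}
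\newcommand\Sym{\mathfrak{S}}
\newcommand\h{\mathfrak{h}}
\newcommand\op{\mathrm{op}}

\begin{document}

\thispagestyle{empty}
\begin{center}\LARGE
Growth of cohomology for Hopf algebras\\ and finite tensor categories
\end{center}
\vskip 2em
\begin{center}
Claude. Autonomous unpublished manuscript
\end{center}
\vskip 2em

\begin{abstract}
We prove that in every finite tensor category over a field of characteristic zero the dimension of $\Ext^n(X,Y)$ is at most $n^{O(\log n)}$. In particular, the cohomology of every finite-dimensional complex Hopf algebra grows subexponentially. The finite generation conjecture of Etingof and Ostrik predicts polynomial growth, while the general bound available so far was exponential. The result follows from a bound of the same form on the length of the braid group representations attached to a braided finite tensor category. In positive characteristic we prove polynomial growth for all symmetric finite tensor categories.

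As applications in characteristic zero, we extend Webb's theorem on Auslander--Reiten components to all finite tensor categories, and we show that all zeros of the Hilbert series of a finite-dimensional Nichols algebra over a finite group are roots of unity.
\end{abstract}

\newpage
\tableofcontents

\section{Introduction}

Let $\Cc$ be a finite tensor category, for example the category of modules over a finite-dimensional Hopf algebra. The failure of $\Cc$ to be semisimple is measured by the spaces $\Ext^n_\Cc(X,Y)$, and this paper is about how fast their dimensions can grow with $n$.

For modules over an arbitrary finite-dimensional algebra the growth is at most exponential, and exponential growth occurs already for symmetric algebras whose radical has cube zero. A tensor product is expected to change this completely. Etingof and Ostrik conjectured that the cohomology of a finite tensor category is finitely generated \cite[Conj.\,2.18]{EO}, which would make the growth polynomial. The conjecture has been verified for many families, each time by using the particular structure of the family. To our knowledge, the exponential bound has not been improved in general, not even for Hopf algebras over the complex numbers.

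\medskip

Our first main result is the bound $n^{O(\log n)}$ for all finite tensor categories in characteristic zero (Theorem \ref{thm:main1}). It needs no braiding, pivotal structure, grading or fibre functor. It falls short of the conjectured polynomial bound by the logarithm in the exponent, and we do not prove finite generation. It is nevertheless strong enough to give several of the expected consequences of the conjecture (Corollary \ref{cor:main}).

\medskip

The bound is a consequence of our second main result, which concerns braid groups. An object $Y$ of a braided finite tensor category gives a representation of the braid group $B_n$ for each $n$, typically of exponentially growing dimension. We show that this representation has only $n^{O(\log n)}$ composition factors (Theorem \ref{thm:main2}). The braiding therefore cuts $Y^{\ot n}$ into small direct summands. If $Y$ is the first syzygy of the tensor unit, the $n$th syzygy is an indecomposable summand of $Y^{\ot n}$, and so it is small as well.

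The idea behind the count is to regard $2n$ strands labelled by $Y$ as $n$ strands labelled by $Y \ot Y$, and then to replace $Y \ot Y$ by the sum of its composition factors. There are only finitely many simple objects, so this returns us to the same problem with half as many strands. A hook condition on Young diagrams shows that the price is only a polynomial factor.

\medskip

The counting argument needs characteristic zero. Our third main result treats symmetric finite tensor categories in positive characteristic by a different method, and here we obtain the full polynomial bound (Theorem \ref{thm:main3}).

\medskip

Our starting point was the paper \cite{DR} of Davydov and Runkel. They build tensor categories $\Rep_\Sc(H)+\Sc$ from self-dual Hopf algebras $H$ in a braided category $\Sc$, and their main example is the non-semisimple category of symplectic fermions. In that example $H$ is an exterior algebra, the cohomology is given by a polynomial ring, and the braid group representations of $H$-modules have the same composition factors as tensor powers of a super-vector space. Neither description is available for a general $H$ or $\Sc$. Theorems \ref{thm:main1} and \ref{thm:main2} say that the size of these invariants is nonetheless always close to what one sees for symplectic fermions.

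\bigskip

Section \ref{sec:results} fixes conventions and contains the precise statements, together with comments on earlier work. The two theorems in characteristic zero are proved in Section \ref{sec:braid}, and the theorem in positive characteristic in Section \ref{sec:sym}. Section \ref{sec:ex} is devoted to examples and applications.

\section{Conventions and main results}\label{sec:results}

\subsection{Finite tensor categories and braid groups}\label{sec:conv}

The ground field $k$ is algebraically closed. A {\em finite tensor category} is a rigid $k$-linear monoidal category with simple unit $\one$ which, as a linear category, is equivalent to the category of finite-dimensional modules over a finite-dimensional algebra. We use the following standard facts, see \cite{EO} and \cite[Ch.\,4,\,6,\,7]{EGNO}.
\begin{itemize}
\item[(F1)] The tensor product is exact in each variable. The tensor product of a projective object with any object is projective. Projective and injective objects coincide.
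\item[(F2)] The centre $\Zc(\Cc)$ is a braided finite tensor category. The forgetful functor $\Zc(\Cc)\to\Cc$ is exact and takes projective objects to projective objects.
\item[(F3)] The Deligne product of two braided finite tensor categories is a braided finite tensor category. Its simple objects and their projective covers are the external products of those of the factors.
\end{itemize}

\begin{notation}\label{not:main}
$\Cc$ is a finite tensor category, which we take to be strict. The length of an object or of a module $X$ is written $\len(X)$. We denote by $r$ the number of isomorphism classes of simple objects of $\Cc$, by $L$ the direct sum of one simple object from each class, and by $P$ the projective cover of $L$. Thus
$$
  \dim\Hom(P,X)=\len(X) \ .
$$
The largest multiplicity of a simple object as a composition factor of $L\ot L$ is called $N$. Finally, $\Omega X$ is the kernel of the projective cover of $X$.
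\end{notation}

Exactness of the tensor product gives
\begin{equation}\label{eq:len}
  \len(X\ot Y)\le Nr\,\len(X)\len(Y)
  \quad,\qquad
  \len(L^{\ot m})\le (Nr)^m \ .
\end{equation}
If $Q_\bullet$ is a projective resolution of $\one$, then $Q_\bullet\ot X$ is a projective resolution of $X$. Since $\dim\Hom(X,Y)\le\len(X)\len(Y)$ for all $X,Y$, it follows that
\begin{equation}\label{eq:ext}
  \dim\Ext^n_\Cc(X,Y)\le Nr\,\len(Q_n)\len(X)\len(Y) \ .
\end{equation}
Hence it is enough to find small resolutions of the unit.

\medskip

Suppose now that $\Cc$ is braided. The braid group $B_n$ acts on $Y^{\ot n}$, and hence on the finite-dimensional vector space
\begin{equation}
  V_n(Y)=\Hom(P,Y^{\ot n}) \ .
\end{equation}
By $\len V_n(Y)$ we always mean its length as a $B_n$-module. The pure braid group is the kernel of the projection from $B_n$ to the symmetric group $\Sym_n$.

\begin{definition}
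A simple $B_n$-module is {\em symmetric} if the pure braid group acts trivially on it. We write $s_n(Y)$ for the number of symmetric composition factors of $V_n(Y)$, counted with multiplicity.
\end{definition}

In characteristic zero the symmetric simple modules are the Specht modules $[\lambda]$, where $\lambda=(\lambda_1\ge\lambda_2\ge\dots)$ is a partition of $n$. Besides the hook length formula we need two facts about them.
\begin{itemize}
\item[(S1)] (Branching rule.) If $\mu$ is a partition of $m$ whose diagram is contained in that of $\lambda$, then $[\mu]$ occurs in the restriction of $[\lambda]$ to $\Sym_m$.
\item[(S2)] (Hook theorem \cite{BR}.) Let $\Sym_n$ act on the $n$th tensor power of the super-vector space $k^{a|b}$ with the Koszul sign rule. Then $[\lambda]$ occurs in $(k^{a|b})^{\ot n}$ if and only if $\lambda_{a+1}\le b$.
\end{itemize}

\subsection{Results}

We begin with the bound on cohomology.

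\begin{theorem}\label{thm:main1}
Let $\Cc$ be a finite tensor category over a field $k$ of characteristic zero. There is a constant $c$, depending only on $\Cc$, such that for all $X,Y\in\Cc$ and all $n\ge2$,
$$
  \dim\Ext^n_\Cc(X,Y)~\le~\len(X)\,\len(Y)\; n^{\,c\log n} \ .
$$
The $n$th term of the minimal projective resolution of $X$ has length at most $\len(X)\,n^{\,c\log n}$.
\end{theorem}

\begin{remark}\label{rem:main1}
(i) The proof is completed in Section \ref{sec:braid-to-res}. By extension of scalars, the theorem gives $\dim \Ext^n_H(X,Y)\le n^{O(\log n)}$ for finite-dimensional modules over any finite-dimensional Hopf or quasi-Hopf algebra $H$ over any field of characteristic zero.
\\[.3em]
(ii) The conjecture of Etingof and Ostrik states that $\Ext^\bullet_\Cc(\one,\one)$ is a finitely generated algebra and that each $\Ext^\bullet_\Cc(\one,X)$ is a finitely generated module over it. Among the known cases are finite group schemes \cite{FS}, finite supergroup schemes \cite{Dr}, small quantum groups \cite{GK}, and large classes of pointed Hopf algebras over abelian groups \cite{MPSW,AAPW}. In these cases the growth is polynomial. The point of Theorem \ref{thm:main1} is that it has no hypothesis on $\Cc$.
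\\[.3em]
(iii) We reduce to the braided case by passing to the centre. For the finite generation conjecture, this reduction is studied by Negron and Plavnik \cite{NP}.
\end{remark}

Theorem \ref{thm:main1} is deduced from the following statement about braided categories.

\begin{theorem}\label{thm:main2}
Let $\Cc$ be a braided finite tensor category over a field $k$ of characteristic zero, and let $Y\in\Cc$. There is a constant $c$ such that for all $n\ge2$:
\\[.3em]
(i) The $B_n$-module $V_n(Y)$ has at most $n^{\,c\log n}$ composition factors.
\\[.3em]
(ii) Every indecomposable direct summand of $Y^{\ot n}$ has length at most $n^{\,c\log n}$.
\end{theorem}

\begin{remark}\label{rem:main2}
(i) The theorem follows from Propositions \ref{prop:all} and \ref{prop:summand}. The modules $V_n(Y)$ need not be semisimple, and the image of $B_n$ need not be finite.
\\[.3em]
(ii) For symmetric $\Cc$ the bound is polynomial, by Deligne's theorem \cite{De} and super Schur--Weyl duality \cite{BR}. Schur--Weyl duality is used to control the indecomposable summands of tensor powers in \cite{COT}.
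\\[.3em]
(iii) One step of our proof (Lemma \ref{lem:hook}) confines Young diagrams to a hook by comparing an exponential bound with the dimension of a rectangular Specht module. This idea is due to Amitsur and Regev in the theory of polynomial identities \cite{AR}, and it also appears in \cite{De}. We apply it to the symmetric composition factors of a braid group representation and combine it with the doubling of strands.
\\[.3em]
(iv) The logarithm enters only in the proof of Proposition \ref{prop:sym}. A polynomial bound there would make Theorems \ref{thm:main1} and \ref{thm:main2} polynomial.
\end{remark}

In characteristic $p$ we cannot count composition factors in this way. For symmetric categories there is a substitute, namely the action of $\Zb/p\Zb$ on the $p$th tensor power of a resolution.

\begin{theorem}\label{thm:main3}
Let $\Cc$ be a symmetric finite tensor category over a field $k$ of characteristic $p>0$. There is a constant $c$, depending only on $\Cc$, such that for all $X,Y\in\Cc$ and all $n\ge2$,
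$$
  \dim\Ext^n_\Cc(X,Y)~\le~\len(X)\,\len(Y)\; n^{\,c} \ .
$$
\end{theorem}

\begin{remark}
(i) For categories with a symmetric fibre functor to super-vector spaces this follows from \cite{FS,Dr}. The theorem also covers those without one, such as the categories of \cite{BEO} and the representation categories of finite group schemes in them. The cohomology of the categories of \cite{BEO} is investigated in \cite{BE}.
\\[.3em]
(ii) The proof, given in Section \ref{sec:sym}, borrows Steenrod's cyclic power construction and the principle of Smith theory that free orbits are invisible to Tate cohomology. It does not apply to general braided categories, where the $p$th power of the cyclic braid is the full twist instead of the identity.
\end{remark}

The following consequences of Theorem \ref{thm:main1} are proved in Section \ref{sec:ex}, where we also recall the notions involved and the previously known cases.

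\begin{corollary}\label{cor:main}
Let $k$ have characteristic zero and let $\Cc$ be a finite tensor category over $k$.
\\[.3em]
(i) The tree class of every component of the stable Auslander--Reiten quiver of $\Cc$ is a finite Dynkin diagram, a Euclidean diagram, or one of $A_\infty$, $D_\infty$, $A_\infty^\infty$.
\\[.3em]
(ii) For $X,Y\in\Cc$, the series $\sum_n\dim\Ext^n_\Cc(X,Y)\,t^n$ either has the unit circle as its natural boundary, or it is a rational function whose coefficients grow polynomially. In a block of $\Cc$ whose basic algebra is Koszul, all $\Ext$-spaces grow polynomially.
\\[.3em]
(iii) Let $R=\bigoplus_{w\ge0}R_w$ with $R_0=k$ be a finite-dimensional graded Hopf algebra in the category of Yetter--Drinfeld modules over a finite-dimensional Hopf algebra. Then all zeros of $\sum_w\dim(R_w)\,t^w$ are roots of unity.
\end{corollary}

\section{Braid groups and resolutions in characteristic zero}\label{sec:braid}

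This section contains the proofs of Theorems \ref{thm:main2} and \ref{thm:main1}. Throughout, $k$ has characteristic zero and Notations \ref{not:main} are in force. The category $\Cc$ is braided, except in the proof of Theorem \ref{thm:main1} at the very end.

\subsection{Symmetric composition factors}\label{sec:symfactors}

We first bound the number of symmetric composition factors when the number of strands is a power of two.

\begin{proposition}\label{prop:sym}
For each $Y\in\Cc$ there is a constant $c$ such that $s_{2^j}(Y)\le 2^{\,cj^2}$ for all $j\ge1$.
\end{proposition}

Four lemmas prepare the proof. Set
\begin{equation}
  h=6Nr \ .
\end{equation}

\begin{lemma}\label{lem:hook}
If $[\lambda]$ is a composition factor of $V_n(L)$, then $[\lambda]$ occurs in $(k^{h|h})^{\ot n}$.
\end{lemma}

\begin{proof}
Let $\mu$ be a partition of $m$ whose diagram is contained in that of $\lambda$. We claim that $[\mu]$ is a composition factor of $V_m(L)$. Let $B_m\subset B_n$ act on the first $m$ strands. By (S1), $[\mu]$ is a composition factor of the restriction of $V_n(L)$ to $B_m$. Rigidity gives an isomorphism of $B_m$-modules
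\begin{equation}
  V_n(L)=\Hom\big(P,L^{\ot m}\ot L^{\ot(n-m)}\big)\cong\Hom\big(P\ot Z,L^{\ot m}\big) \ ,
\end{equation}
where $Z$ is the appropriate dual of $L^{\ot(n-m)}$. The object $P\ot Z$ is projective, so it is a direct summand of a sum of copies of $P$. Hence the restriction of $V_n(L)$ is a direct summand of a sum of copies of $V_m(L)$, and the claim follows. By \eqref{eq:len} we obtain
\begin{equation}\label{eq:dim-mu}
  \dim[\mu]\le\dim V_m(L)\le(Nr)^m \ .
\end{equation}

Now let $\mu$ be the square with $h$ rows and $h$ columns, so that $m=h^2$. All its hook lengths are less than $2h$. The hook length formula and $m!\ge(m/e)^m$ give
\begin{equation}
  \dim[\mu]~\ge~\frac{m!}{(2h)^m}~\ge~\Big(\frac{h}{2e}\Big)^{m}~>~(Nr)^m \ .
\end{equation}
Comparing with \eqref{eq:dim-mu}, we see that $\lambda$ does not contain this square. Thus $\lambda_{h+1}\le\lambda_h<h$, and (S2) applies.
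\end{proof}

\begin{lemma}\label{lem:super}
Let $E$ be a super-vector space of total dimension $d$. The $\Sym_n$-module $E^{\ot n}$ has length at most $(n+1)^{d^2}$.
\end{lemma}

\begin{proof}
The module is semisimple, so its length is at most $\dim\End_{\Sym_n}(E^{\ot n})$. Choose a homogeneous basis of $E$. The matrix units of $\End(E^{\ot n})$ are indexed by words of length $n$ in $d^2$ letters, and conjugation by $\Sym_n$ permutes them up to sign. Each orbit contributes at most one dimension to the invariants. An orbit is determined by how often each letter occurs, so there are at most $(n+1)^{d^2}$ orbits.
\end{proof}

The next lemma compares an arbitrary object with $L$.

\begin{lemma}\label{lem:compare}
Suppose that each simple object occurs at most $M$ times as a composition factor of $Y$. Then
$$
  s_n(Y)\le(n+1)^{4h^2M^2}\,s_n(L) \ .
$$
\end{lemma}

\begin{proof}
Choose a composition series $Y=Y_0\supset Y_1\supset\cdots$ and let $\gr Y$ be the sum of its factors. Filter $Y^{\ot n}$ by the subobjects
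\begin{equation}
  \sum_{i_1+\dots+i_n=i} Y_{i_1}\ot\cdots\ot Y_{i_n} \quad,\qquad i\ge0 \ .
\end{equation}
Since the tensor product is exact, the associated graded object is $(\gr Y)^{\ot n}$. Since the braiding is natural, $B_n$ preserves the filtration, and it acts on $(\gr Y)^{\ot n}$ through the braiding of $\gr Y$. The functor $\Hom(P,-)$ is exact, so $V_n(Y)$ and $V_n(\gr Y)$ have the same composition factors.

The object $\gr Y$ is a direct summand of $L\ot k^M$. Therefore $V_n(\gr Y)$ is a direct summand of
\begin{equation}\label{eq:mult-space}
  V_n(L\ot k^M)\cong V_n(L)\ot(k^M)^{\ot n} \ ,
\end{equation}
where $B_n$ acts on $(k^M)^{\ot n}$ by permuting the factors. It remains to count the symmetric composition factors of $U\ot(k^M)^{\ot n}$ for each composition factor $U$ of $V_n(L)$.

Suppose that $U$ is not symmetric. By Clifford's theorem, its restriction to the pure braid group is a direct sum of mutually conjugate simple modules. None of them is trivial, for otherwise all of them would be. As a module over the pure braid group, $U\ot(k^M)^{\ot n}$ is a sum of copies of $U$. So it has no symmetric composition factor.

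Suppose that $U$ is symmetric. By Lemma \ref{lem:hook}, $U\ot(k^M)^{\ot n}$ embeds into
\begin{equation}
  (k^{h|h})^{\ot n}\ot(k^M)^{\ot n}\cong(k^{hM|hM})^{\ot n} \ .
\end{equation}
By Lemma \ref{lem:super} its length is at most $(n+1)^{4h^2M^2}$. Summing over the $s_n(L)$ symmetric factors $U$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:double}
We have $s_{2n}(L)\le s_n(L\ot L)$.
\end{lemma}

\begin{proof}
Replacing each strand by two parallel strands defines a homomorphism $B_n\to B_{2n}$ which takes pure braids to pure braids. By the hexagon axioms, $V_n(L\ot L)$ is the pullback of $V_{2n}(L)$ along this homomorphism. Take a composition series of the $B_{2n}$-module $V_{2n}(L)$. Each of its symmetric factors pulls back to a non-zero $B_n$-module on which pure braids act trivially, and so contributes at least one symmetric composition factor to $V_n(L\ot L)$.
\end{proof}

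\begin{proof}[Proof of Proposition \ref{prop:sym}]
Put $a=4h^2N^2$. Lemma \ref{lem:double}, together with Lemma \ref{lem:compare} for the object $L\ot L$, gives the recursion
\begin{equation}\label{eq:recursion}
  s_{2n}(L)\le(n+1)^{a}\,s_n(L)\le(2n)^a\,s_n(L) \ .
\end{equation}
As $s_1(L)=r$, induction on $j$ yields $s_{2^j}(L)\le r\,2^{\,aj(j+1)/2}$. Applying Lemma \ref{lem:compare} to $Y$, we find
\begin{equation}
  s_{2^j}(Y)\le r\,2^{\,aj(j+1)/2\,+\,4h^2\len(Y)^2(j+1)} \ ,
\end{equation}
which is at most $2^{\,cj^2}$ for a suitable $c$ and all $j\ge1$.
\end{proof}

\subsection{From symmetric factors to all factors}

Part (i) of Theorem \ref{thm:main2} is the following statement.

\begin{proposition}\label{prop:all}
For each $Y\in\Cc$ there is a constant $c$ such that $\len V_n(Y)\le n^{\,c\log n}$ for all $n\ge2$.
\end{proposition}

We have to remove two restrictions from Proposition \ref{prop:sym}. The first is the one on the number of strands.

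\begin{lemma}\label{lem:pad}
If $n\le n'$, then $\len V_n(Y)\le\len V_{n'}(Y\oplus\one)$.
\end{lemma}

\begin{proof}
Expand $(Y\oplus\one)^{\ot n'}$ as a direct sum over the subsets of $\{1,\dots,n'\}$ which record the positions of the factors $Y$. The summands belonging to subsets of size $n$ are permuted transitively by $B_{n'}$. The stabiliser $B\subset B_{n'}$ of $\{1,\dots,n\}$ has finite index. Because the braiding with $\one$ is trivial, $B$ acts on the corresponding summand $Y^{\ot n}$ through the surjection $B\to B_n$ which erases the last $n'-n$ strands. Thus $V_{n'}(Y\oplus\one)$ contains the module induced from the $B$-module $V_n(Y)$. Induction is exact and takes non-zero modules to non-zero modules, so it does not decrease the length.
\end{proof}

The second is the restriction to symmetric factors. Let $\Cc^\op$ be the opposite category of $\Cc$, with the same tensor product. The inverse braidings $c_{X,Y}^{-1}:Y\ot X\to X\ot Y$ of $\Cc$, read as morphisms $X\ot Y\to Y\ot X$ in $\Cc^\op$, make it a braided finite tensor category.

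\begin{lemma}\label{lem:dual}
We have $\len V_n(Y)\le s_n(Y\boxtimes Y)$, where the right hand side is computed in $\Cc\boxtimes\Cc^\op$.
\end{lemma}

\begin{proof}
In $\Cc^\op$ the role of $P$ is played by the injective hull $I$ of $L$ in $\Cc$. There is a natural isomorphism $\Hom_\Cc(-,I)\cong\Hom_\Cc(P,-)^*$. Indeed, if we write $\Cc$ as the category of modules over a basic algebra $A$, then $P=A$ and $I=A^*$. The generators of $B_n$ act on
\begin{equation}
  \Hom_{\Cc^\op}(I,Y^{\ot n})=\Hom_\Cc(Y^{\ot n},I)\cong V_n(Y)^*
\end{equation}
by precomposition with inverse braidings, so this is the contragredient of $V_n(Y)$. By (F3),
\begin{equation}
  V_n(Y\boxtimes Y)\cong V_n(Y)\ot V_n(Y)^*
\end{equation}
with the diagonal action of $B_n$. If $U_1,\dots,U_q$ are the composition factors of $V_n(Y)$, this module has a filtration with factors $U_i\ot U_j^*$. Each of the $q$ modules $U_i\ot U_i^*$ contains the trivial module, which is symmetric.
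\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:all}]
Given $n\ge2$, choose $j$ with $n\le2^j<2n$. Then $1\le j\le2\log_2n$. Lemmas \ref{lem:pad} and \ref{lem:dual} give
\begin{equation}
  \len V_n(Y)\le\len V_{2^j}(Y\oplus\one)\le s_{2^j}\big((Y\oplus\one)\boxtimes(Y\oplus\one)\big) \ .
\end{equation}
By Proposition \ref{prop:sym}, applied in $\Cc\boxtimes\Cc^\op$, the right hand side is at most $2^{\,cj^2}\le n^{\,4c\log_2n}$ for a constant $c$ which does not depend on $n$.
\end{proof}

\subsection{From braid groups to projective resolutions}\label{sec:braid-to-res}

The next proposition shows that part (ii) of Theorem \ref{thm:main2} follows from part (i).

\begin{proposition}\label{prop:summand}
If $T$ is an indecomposable direct summand of $Y^{\ot n}$, then $\len(T)\le\len V_n(Y)$.
\end{proposition}

\begin{proof}
Let $A_n$ be the image of the group algebra of $B_n$ in $\End(Y^{\ot n})$. It is a finite-dimensional algebra, so its unit is a sum of orthogonal primitive idempotents $e_i\in A_n$. Then $Y^{\ot n}=\bigoplus_ie_iY^{\ot n}$ in $\Cc$. By the Krull--Schmidt theorem, $T$ is isomorphic to a direct summand of one of the $e_iY^{\ot n}$. For this $i$,
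\begin{equation}
  \len(T)\le\len(e_iY^{\ot n})=\dim e_iV_n(Y)=\dim\Hom_{A_n}\big(A_ne_i,V_n(Y)\big) \ .
\end{equation}
The module $A_ne_i$ is the projective cover of a simple $A_n$-module $U$. Since $k$ is algebraically closed, the last number is the multiplicity of $U$ as a composition factor of $V_n(Y)$.
\end{proof}

\begin{lemma}\label{lem:syzygy}
For $n\ge1$, the object $\Omega^n\one$ is zero or an indecomposable direct summand of $(\Omega\one)^{\ot n}$.
\end{lemma}

\begin{proof}
Let $P_\one$ be the projective cover of $\one$, and tensor $0\to\Omega\one\to P_\one\to\one\to0$ with an object $X$. The result is exact with projective middle term, so $\Omega\one\ot X$ is the direct sum of $\Omega X$ and a projective object. By induction, $\Omega^n\one$ is a direct summand of $(\Omega\one)^{\ot n}$. If $\one$ is projective, then $\Omega^n\one=0$. Otherwise $\Omega^n\one$ is indecomposable, because over a self-injective algebra $\Omega$ takes non-projective indecomposable modules to non-projective indecomposable modules.
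\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
Now $\Cc$ is an arbitrary finite tensor category. Let $Q_\bullet$ be the minimal projective resolution of the unit in the braided category $\Zc(\Cc)$. By Lemma \ref{lem:syzygy} and Theorem \ref{thm:main2}\,(ii), applied to $Y=\Omega\one\in\Zc(\Cc)$,
\begin{equation}
  \len(Q_n)=\len(\Omega^n\one)+\len(\Omega^{n+1}\one)\le n^{O(\log n)} \ .
\end{equation}
By (F2), the image of $Q_\bullet$ in $\Cc$ is a projective resolution of $\one$. The forgetful functor is exact and $\Zc(\Cc)$ has finitely many simple objects, so lengths increase at most by a constant factor. The bound on $\Ext$ now follows from \eqref{eq:ext}. The minimal projective resolution of $X$ is a direct summand of $Q_\bullet\ot X$, so the second assertion follows from \eqref{eq:len}.
\end{proof}

\section{Resolutions in symmetric categories of characteristic $p$}\label{sec:sym}

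Here we prove Theorem \ref{thm:main3}. Thus $k$ has characteristic $p>0$ and $\Cc$ is symmetric. Nothing from Section \ref{sec:braid} is used.

Let $Q_\bullet$ be the minimal projective resolution of $\one$. The number of indecomposable summands of $Q_n$ is $b_n=\dim\Ext^n_\Cc(\one,L)$, and we set
\begin{equation}
  \beta(u)=b_0+b_1+\dots+b_u \ .
\end{equation}
Fix $\ell\ge1$ such that $\rad^\ell X=0$ for all $X\in\Cc$. The theorem will follow from a recursion similar to \eqref{eq:recursion}, but with a constant in place of the polynomial factor.

\begin{proposition}\label{prop:smith}
Let $\kappa=\dim\Hom(P^{\ot p},L)$. For all $u\ge0$,
$$
  \beta(u)\le\kappa\;\beta\big(\lfloor u/p\rfloor+\ell\big) \ .
$$
\end{proposition}

\subsection{The cyclic power of a resolution}

Let $G=\Zb/p\Zb$. For a bounded complex $D$ of finite-dimensional $kG$-modules, let $t(D)$ be the dimension of the Tate hypercohomology $\hat H^0(G,D)$. We use the following standard properties, cf.\ \cite[Ch.\,VI,\,VII]{Br}.
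\begin{itemize}
\item[(T1)] $\hat H^0(G,-)$ is a cohomological functor on the bounded derived category of $kG$-modules. In particular, $t$ is subadditive on short exact sequences of complexes.
\item[(T2)] Let $D$ consist of a single module $U$, placed in any degree. Then $t(D)\le\dim U$. Equality holds if $G$ acts trivially on $U$, and $t(D)=0$ if $U$ is free.
\end{itemize}

The complex $K=Q_\bullet^{\ot p}$ is a projective resolution of $\one$. The group $G$ acts on it by cyclic permutation of the factors, using the symmetry of $\Cc$ and the Koszul sign rule. The augmentation $K\to\one$ is $G$-invariant. We consider the cochain complex of $kG$-modules
\begin{equation}
  D=\Hom(K,L) \ ,
\end{equation}
whose $n$th cohomology has dimension $b_n$. Its truncation $\tau_{\le u}D$ is the subcomplex consisting of $D^n$ for $n<u$ and of the cocycles in degree $u$.

\begin{lemma}\label{lem:lower}
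Let $D'\subset D$ be a $G$-stable subcomplex with $\tau_{\le u}D\subset D'\subset\tau_{\le w}D$ for some $u\le w$. Then $t(D')\ge\beta(u)$.
\end{lemma}

\begin{proof}
Let $L\to I^\bullet$ be an injective resolution. The maps
\begin{equation}
  \Hom(K,L)\longrightarrow\Hom(K,I^\bullet)\longleftarrow\Hom(\one,I^\bullet)
\end{equation}
are $G$-equivariant quasi-isomorphisms, and $G$ acts trivially on the last complex. A complex of vector spaces splits. Hence in the derived category of $kG$-modules, $D$ is the direct sum of its shifted cohomology groups, each with trivial action.

It follows from (T2) that $t(\tau_{\le u}D)=\beta(u)$. It also follows that the inclusion $\tau_{\le u}D\to\tau_{\le w}D$ has a left inverse in the bounded derived category. By (T1) this inclusion induces an injective map on $\hat H^0(G,-)$, and that map factors through $\hat H^0(G,D')$.
\end{proof}

\subsection{Truncation by the radical filtration}

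We now construct a subcomplex $D'$ as in Lemma \ref{lem:lower} whose terms are nearly free. Define a decreasing filtration of $Q_\bullet$ by
\begin{equation}
  F^wQ_m=\rad^{w-m}Q_m \ ,
\end{equation}
where $\rad^i Q_m=Q_m$ for $i\le0$. The resolution is minimal, so the differential maps $\rad^iQ_m$ into $\rad^{i+1}Q_{m-1}$ for all $i$. Hence each $F^wQ_\bullet$ is a subcomplex. The subcomplexes
\begin{equation}
  F^wK=\sum_{w_1+\dots+w_p=w}F^{w_1}Q_\bullet\ot\cdots\ot F^{w_p}Q_\bullet
\end{equation}
of $K$ are $G$-stable, and they satisfy
\begin{equation}\label{eq:range}
  F^wK_n=K_n\quad\text{for }w\le n
  \quad,\qquad
  F^wK_n=0\quad\text{for }w\ge n+p\ell \ .
\end{equation}
Put $D_w=\Hom(K/F^{w+1}K,L)$. This is a $G$-stable subcomplex of $D$.

\begin{lemma}\label{lem:upper}
We have $t(D_w)\le\kappa\,\beta(\lfloor w/p\rfloor)$.
\end{lemma}

\begin{proof}
Decompose each $Q_m$ into indecomposable projective objects. Let $(E_a)$ be the family of all summands obtained in this way, and let $m(a)$ be the degree in which $E_a$ lies. The radical filtration is compatible with direct sums. So, if we forget the differential, $D_w$ is a direct sum of subspaces
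\begin{equation}
  D_w(a_1,\dots,a_p)\subset\Hom(E_{a_1}\ot\cdots\ot E_{a_p},L) \ ,
\end{equation}
placed in degree $m(a_1)+\dots+m(a_p)$. The group $G$ permutes these subspaces by rotating the indices.

Since $p$ is prime, every non-constant tuple has a free orbit, and the subspaces in such an orbit add up to a free $kG$-module. The constant tuple $(a,\dots,a)$ gives a module of dimension at most $\kappa$ in degree $p\,m(a)$. By \eqref{eq:range} it is zero unless $p\,m(a)\le w$, and there are $\beta(\lfloor w/p\rfloor)$ indices $a$ with this property. The complex $D_w$ is bounded, so filtering it by degree and applying (T1) and (T2) gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:smith}]
Take $w=u+p\ell$. By \eqref{eq:range}, $D_w$ agrees with $D$ in degrees $\le u$ and vanishes in degrees $>w$. In particular, its elements of degree $w$ are cocycles. Thus $\tau_{\le u}D\subset D_w\subset\tau_{\le w}D$, and Lemmas \ref{lem:lower} and \ref{lem:upper} give
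$\beta(u)\le t(D_w)\le\kappa\,\beta(\lfloor u/p\rfloor+\ell)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main3}]
For $u\ge4\ell$ we have $\lfloor u/p\rfloor+\ell\le\frac34u$. After $O(\log u)$ applications of Proposition \ref{prop:smith}, the argument of $\beta$ has dropped below $4\ell$. Hence
\begin{equation}
  \beta(u)\le\kappa^{O(\log u)}\beta(4\ell)\le u^{O(1)} \ .
\end{equation}
Since $\len(Q_n)\le\len(P)\,b_n$, the theorem follows from \eqref{eq:ext}.
\end{proof}

\section{Examples and applications}\label{sec:ex}

In this section $k$ has characteristic zero.

\subsection{Symplectic fermions and vertex operator algebras}

Let $\h$ be a purely odd super-vector space of dimension $d>0$ with a non-degenerate super-symmetric pairing, and let $H$ be its symmetric algebra in the category $\Sc$ of super-vector spaces. The category of symplectic fermions in \cite{DR} is a braided $\Zb/2\Zb$-extension of $\Cc_0=\Rep_\Sc(H)$.

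The simple objects of $\Cc_0$ are the even and the odd trivial module, so $L=k^{1|1}$. As an ordinary algebra, $H$ is an exterior algebra, and the Koszul resolution gives
\begin{equation}\label{eq:sf}
  \dim\Ext^n_{\Cc_0}(\one,L)=\binom{n+d-1}{d-1} \ .
\end{equation}
The braiding of $\Cc_0$ is not symmetric, but on trivial modules it is that of $\Sc$. By the first step in the proof of Lemma \ref{lem:compare}, $V_n(Y)$ has the same composition factors as the $n$th tensor power of the super-vector space underlying $Y$. Lemma \ref{lem:super} then gives a polynomial bound directly, without any doubling of strands.

In the other direction, Proposition \ref{prop:summand} and Lemma \ref{lem:syzygy} show that $\len V_n(\Omega\one)$ is at least \eqref{eq:sf}. So polynomial growth of arbitrarily high degree occurs in both Theorem \ref{thm:main1} and Theorem \ref{thm:main2}.

\medskip

Symplectic fermions are the basic example of a logarithmic conformal field theory. More generally, let $V$ be a simple, non-negatively graded, self-contragredient and $C_2$-cofinite vertex operator algebra. McRae has shown that the grading-restricted generalised $V$-modules form a modular, not necessarily semisimple, tensor category \cite[Thm.\,4.5]{McR}. Theorems \ref{thm:main1} and \ref{thm:main2} therefore hold in this category for every such $V$.

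\subsection{Auslander--Reiten components}

Write $\Cc$ as the category of modules over a self-injective algebra. We recall some facts from Auslander--Reiten theory, see \cite[Ch.\,4]{Be}. The vertices of the stable Auslander--Reiten quiver are the non-projective indecomposable objects. Each such $X$ is the end term of an almost split sequence $0\to\tau X\to E\to X\to0$. One has $\tau X\cong\Omega^2\nu X$, where the Nakayama functor $\nu$ is an autoequivalence.

By Riedtmann's structure theorem, a connected component of the stable quiver is a quotient of the translation quiver $\Zb T$ of a tree $T$, called its {\em tree class}. The edges of $T$ carry multiplicities $a_{xy}$, which are symmetric because $k$ is algebraically closed.

For group algebras, Corollary \ref{cor:main}\,(i) is due to Webb \cite{We}. Kerner and Zacharia proved it for components over a self-injective algebra whose modules have resolutions of polynomial growth \cite{KZ}. The following argument shows that subexponential growth is enough.

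\begin{proof}[Proof of Corollary \ref{cor:main}\,(i)]
Label the vertices of $\Zb T$ by pairs $(n,x)$ in such a way that $\tau(n,x)=(n+1,x)$, and let $f(n,x)>0$ be the length of the corresponding object. The almost split sequences give
\begin{equation}\label{eq:mesh}
  f(n,x)+f(n+1,x)~\ge~\sum_y a_{xy}\,f(n+\epsilon_{xy},y) \ ,
\end{equation}
where $y$ runs over the neighbours of $x$, and $\epsilon_{xy}\in\{0,1\}$ depends on the orientation of the edge.

By Theorem \ref{thm:main1}, $\len(\Omega^nX)$ grows subexponentially for every object $X$. So does $\len(\Omega^{-n}X)$, since duality exchanges projective covers and injective hulls. The autoequivalence $\nu$ preserves lengths and commutes with $\Omega$. Therefore, for $0<s<1$, the sum
\begin{equation}
  g(x)=\sum_{n\in\Zb}s^{|n|}f(n,x)
\end{equation}
converges. Multiplying \eqref{eq:mesh} by $s^{|n|}$ and summing over $n$, we obtain
\begin{equation}
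  (1+s^{-1})\,g(x)~\ge~s\sum_ya_{xy}\,g(y) \ .
\end{equation}
As $g$ is positive, the adjacency matrix of any finite subgraph of $T$ has spectral radius at most $s^{-1}+s^{-2}$. Letting $s$ tend to $1$, we find that this spectral radius is at most $2$.

The finite connected graphs of spectral radius at most $2$ are the simply laced Dynkin diagrams and the corresponding Euclidean diagrams, including the double edge \cite{Sm}. The Euclidean diagrams have spectral radius exactly $2$, so none of them is a proper subgraph of $T$. Hence a finite $T$ is Dynkin or Euclidean. An infinite $T$ is an increasing union of Dynkin diagrams, and so it is $A_\infty$, $D_\infty$ or $A_\infty^\infty$.
\end{proof}

\subsection{Poincar\'e series and Koszul blocks}

The theorem of P\'olya and Carlson \cite{Ca} concerns power series with integer coefficients which converge in the open unit disc. Such a series either has the unit circle as its natural boundary, or it equals $q(t)/(1-t^a)^b$ for a polynomial $q$ and positive integers $a,b$.

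\begin{proof}[Proof of Corollary \ref{cor:main}\,(ii)]
By Theorem \ref{thm:main1}, the series $\sum_n\dim\Ext^n_\Cc(X,Y)\,t^n$ converges in the open unit disc. The first assertion is therefore the theorem just quoted.

For a finite-dimensional Koszul algebra, the matrix formed by these series for simple $X,Y$ is inverse to the graded Cartan matrix evaluated at $-t$, up to transposition \cite[Sect.\,2.11]{BGS}. Its entries are thus rational functions, and so their coefficients grow polynomially. The case of arbitrary $X,Y$ in the block follows from the long exact sequences.
\end{proof}

\subsection{Graded Hopf algebras in braided categories}

Let $R$ be as in Corollary \ref{cor:main}\,(iii), and let $h_R(t)=\sum_w\dim(R_w)\,t^w$ be its Hilbert series. For the exterior algebra of symplectic fermions it is $(1+t)^d$. The main examples are the finite-dimensional Nichols algebras over finite groups. Over abelian groups, a factorisation of $h_R$ into cyclotomic polynomials comes from a PBW basis. Over non-abelian groups such factorisations were observed in the known examples, see \cite{GHV}, and Lentner and Lochmann explained some of the factors \cite{LL}.

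\begin{proof}[Proof of Corollary \ref{cor:main}\,(iii)]
Let $H$ be the Hopf algebra over which $R$ is a Yetter--Drinfeld module. The bosonisation $R\# H$ is a finite-dimensional Hopf algebra, and it is free as a left $R$-module. A projective resolution of $k$ over $R\# H$ thus restricts to one over $R$. By Theorem \ref{thm:main1}, $\dim\Ext^m_R(k,k)$ grows subexponentially in $m$.

Let $b_{m,w}$ be the number of generators of degree $w$ in the $m$th term of the minimal graded free resolution of $k$ over $R$. Then $b_{m,w}=0$ for $w<m$, and $\sum_wb_{m,w}=\dim\Ext^m_R(k,k)$. Taking the Euler characteristic in each degree gives
\begin{equation}
  h_R(t)\cdot\sum_{w\ge0}\Big(\sum_{m=0}^w(-1)^m\,b_{m,w}\Big)t^w~=~1 \ .
\end{equation}
The coefficient of $t^w$ in the second factor has absolute value at most $\sum_{m\le w}\dim\Ext^m_R(k,k)$. So this factor converges for $|t|<1$, and $h_R$ has no zero in the open unit disc.

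Since $h_R$ has integer coefficients and constant term $1$, the inverses of its zeros are the zeros of a monic integer polynomial. They are non-zero and lie in the closed unit disc. By Kronecker's theorem they are roots of unity.
\end{proof}

\end{document}
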